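\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}

\def\R{{\mathbb R}}
\def\Isom{\operatorname{Isom}}
\def\Min{\operatorname{Min}}
\def\Fix{\operatorname{Fix}}
\def\e{\varepsilon}

\title[The Tits alternative for isometry groups]
{The Tits alternative for isometry groups of CAT(0) spaces with factors of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cocompact CAT(0) spaces whose irreducible factors have no 3-flats include
arbitrary finite products of trees, CAT(0) 2-complexes and developments of
non-spherical triangles of finite groups. We show that if such a space is
geodesically complete, then every group of its isometries, discrete or not,
has amenable closure or contains a discrete non-abelian free subgroup.
Symmetric spaces and Euclidean buildings of any rank may also occur as factors.
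\end{abstract}

\maketitle

\section{Introduction}

Groups of isometries of CAT(0) spaces include Coxeter groups, non-spherical
triangles of finite groups, fundamental groups of non-positively curved
manifolds, and lattices in products of trees and buildings. Free subgroups of
non-spherical triangles of groups were studied in \cite{HK,CL}, and those of
non-spherical Pride groups in \cite{KW}. For cocompact actions, rank rigidity,
and with it an alternative for the acting group, was established for
2-complexes in \cite{BB} and for spaces without 3-flats in \cite{Sta}.

Our concern is with arbitrary groups of isometries. A group satisfies the
{\it Tits alternative} if each of its subgroups is virtually soluble or contains
a non-abelian free subgroup. Tits proved this for finitely generated linear
groups \cite{Tit}, and it is conjectured for every group acting properly and
cocompactly on a CAT(0) space. For non-discrete actions, ``virtually soluble''
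must be replaced by ``has amenable closure'', since the stabilizer of a vertex
in a regular tree can contain finitely generated infinite torsion groups.

Alternatives of this kind are known for actions with bounded stabilizers on
CAT(0) cubical complexes \cite{SW} and CAT(0) 2-complexes \cite{OP}, for proper
actions on products of proper hyperbolic spaces \cite{CW}, and for actions on
buildings of type $\tilde A_2$ \cite{LLS}. For general CAT(0) groups, torsion
subgroups were recently shown to be finite \cite{HIJKW}.

Our main result is the following.

\begin{theorem}\label{thm}
Let $X$ be a proper, geodesically complete CAT(0) space on which $\Isom(X)$ acts
cocompactly. Suppose that each irreducible factor of $X$ that contains a 3-flat
is a symmetric space or a Euclidean building. Then every subgroup of $\Isom(X)$
either has amenable closure or contains a discrete non-abelian free subgroup.
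\end{theorem}

No cell structure is assumed, the rank of $X$ is unrestricted, and the subgroup
need not act properly. The last point is essential even for applications to
discrete groups, since a lattice in a product need not act properly on any
factor. The conjecture itself remains open. Our argument does not reach
irreducible spaces with 3-flats other than symmetric spaces and buildings,
although Claims~\ref{drift}--\ref{pingpong} below hold in every rank.

We now fix our terminology; \cite{BH} is a general reference. An {\it $n$-flat}
is an isometrically embedded copy of $\R^n$. A space is {\it geodesically
complete} if every geodesic segment extends to a line. The group $\Isom(X)$
carries the compact-open topology and is locally compact. For $g\in\Isom(X)$
we write $|g|$ for the infimum of $d(x,gx)$, and $\Min(g)$ for the set where it
is attained. If $g$ is hyperbolic, then $g^+$ and $g^-$ are the forward and
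backward endpoints of its axes.

The boundary $\partial X$ carries the cone topology, in which it is compact.
The {\it Tits angle} $\angle$ takes values in $[0,\pi]$ and is lower
semicontinuous on $\partial X\times\partial X$. Two points are {\it antipodal}
if their angle is $\pi$. The associated length space is the {\it Tits boundary},
which is CAT(1); geodesics in $\partial X$ are always those of this space.
We write $f_\xi$ for a Busemann function of $\xi$. It is convex and 1-Lipschitz,
$f_\xi(x)-f_\xi(y)$ is continuous in $(\xi,x,y)$, and
\begin{equation}\label{slope}
\lim_{t\to\infty}f_\xi(c(t))/t=-\cos\angle(\xi,\eta)
\end{equation}
for every ray $c$ to $\eta$.

\section{Proof of Theorem~\ref{thm}}

The method grew out of the $\pi$-convergence of \cite{Kar,PS} and the study of
invariant subsets of the boundary in \cite{GS,Ric}. Random walks enter through
\cite{Gui,KM}, as they do in \cite{HIJKW}. The use of a periodic axis to control
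branching at infinity is inspired by \cite{Sta}. We show that a group without
free subgroups has a limit set containing a point at every distance between any
two of its antipodal points, and that this cannot happen in rank two.

By \cite[Theorem~1.9]{CM}, there is a canonical splitting
$X=\R^n\times X_1\times\dots\times X_k$ with irreducible non-Euclidean $X_i$,
and $\Isom(\R^n)\times\prod_i\Isom(X_i)$ is open and of finite index in $\Isom(X)$.
The group $\Isom(\R^n)$ is amenable. A subgroup of the product has amenable
closure if all its projections do, and a discrete free subgroup of a projection
lifts to a discrete free subgroup. Hence we may assume that $X$ is irreducible
and non-Euclidean. Moreover, a group has amenable closure if all its finitely
generated subgroups do.

Put $G=\Isom(X)$ and fix $o\in X$. We suppose that $H\leq G$ is finitely
generated, has non-amenable closure, and has no discrete non-abelian free
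subgroup, and we seek a contradiction.

Given a finitely generated subgroup of $G$, let $\mu$ be the uniform measure
on a finite symmetric generating set containing $1$. Let $w_n$ be the product of
$n$ independent $\mu$-distributed elements. The {\it drift} is the almost sure
limit $A$ of $d(o,w_no)/n$, and it does not depend on $o$.

\begin{claim}\label{drift}
A finitely generated subgroup of $G$ with non-amenable closure has positive drift.
\end{claim}

\begin{proof}
This is Guivarc'h's argument \cite{Gui}. Let $K$ be the closure and let $T$ be
convolution by $\mu$ on $L^2(K)$. If $\|T\|=1$, then the generators have almost
invariant vectors. They therefore fix a mean on the bounded uniformly continuous
functions on $K$, and by density so does $K$. Hence $\|T\|<1$.

Let $K_R=\{g\in K\mid d(o,go)\leq R\}$. By cocompactness, a ball of radius $R$ in
$X$ is covered by exponentially many unit balls. So the left Haar measure
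$|K_R|$ grows at most exponentially. Since
$$
{\mathbb P}(w_n\in K_R)\,|K_1|\leq\langle T^n1_{K_1},1_{K_{R+1}}\rangle
\leq\|T\|^n\,|K_1|^{1/2}|K_{R+1}|^{1/2},
$$
the probability that $d(o,w_no)\leq\e n$ tends to $0$ for small $\e>0$.
\end{proof}

Thus $H$ has drift $A>0$. By the theorem of Karlsson and Margulis \cite{KM},
there is almost surely a ray $c$ with $d(w_no,c(An))=o(n)$. Let $\nu$ be the
law of its endpoint and let $M\subset\partial X$ be the support of $\nu$.
Since $\nu=\sum_g\mu(g)\,g\nu$, the set $M$ is $H$-invariant. For
$p,q\in\partial X$ we write $g_n\colon p\leadsto q$ if $g_n^{-1}o\to p$ and
$g_no\to q$.

\begin{claim}\label{generic}
\begin{itemize}
\item[(i)] Almost every pair, with respect to $\nu\times\nu$, is antipodal.
\item[(ii)] If $\nu(K)>0$, then $\sup_{h\in H}\nu(hK)=1$.
\item[(iii)] For all $p,q\in M$ there is a sequence $g_n\colon p\leadsto q$ in $H$.
\end{itemize}
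\end{claim}

\begin{proof}
Let $\beta=\lim w_no$. Then $\beta=w_n\beta_n$, where $\beta_n$ has law $\nu$
and is independent of $w_1,\dots,w_n$.

(i) Normalize Busemann functions to vanish at $o$. Let $\alpha$ have law $\nu$ and
be independent of the walk. We have $f_\beta(w_no)=-f_{\beta_n}(w_n^{-1}o)$, and
$w_n^{-1}$ has the same law as $w_n$. Therefore
${\mathbb E}f_\beta(w_no)=-{\mathbb E}f_\alpha(w_no)$. Dividing by $n$ and using
(\ref{slope}), we get $-A=A\,{\mathbb E}\cos\angle(\alpha,\beta)$.

(ii) The martingale $\nu(w_n^{-1}K)$ converges almost surely to $1_K(\beta)$.

(iii) The set of pairs $(p,q)$ admitting such a sequence is closed and invariant
under $H\times H$. Let $O$ be an open neighbourhood in $X\cup\partial X$ of a
point of $M$. Then $\liminf{\mathbb P}(w_n^{-1}o\in O)>0$, so with positive
probability $w_n^{-1}o\in O$ infinitely often. Hence the set of $q$ that are
paired with some point of $\overline O$ has positive measure. It is closed and
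$H$-invariant, so it contains $M$ by (ii). Now shrink $O$.
\end{proof}

We shall repeatedly use $\pi$-convergence in the following form. If
$g_n\colon p\leadsto q$, $\eta_n\to\eta$ and $g_n\eta_n\to\eta'$, then
\begin{equation}\label{pi}
\angle(\eta,p)+\angle(\eta',q)\leq\pi.
\end{equation}
To see this, note that $f_{\eta_n}$ is convex on $[o,g_n^{-1}o]$. Its average
slope on the initial piece of length $t$ is thus at most its average slope on
the final piece of length $t$. Letting $n\to\infty$ and then $t\to\infty$ gives
$-\cos\angle(\eta,p)\leq\cos\angle(\eta',q)$.

\begin{claim}\label{pingpong}
Let $Z\subset\partial X$ be closed and $H$-invariant and let $0<r\leq\pi/2$.
Suppose that each point of $M$ is within angle $r$ of $Z$. If $\xi,\xi'\in M$
are antipodal, then some $\eta\in Z$ satisfies $\angle(\eta,\xi)=r$ and
$\angle(\eta,\xi')=\pi-r$.
\end{claim}

\begin{proof}
Write $B(p,s)=\{\eta\in Z\mid\angle(\eta,p)\leq s\}$, a compact set. Open sets
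in this proof are taken in $Z$. By (\ref{pi}), if $g_n\colon p\leadsto q$, then
for large $n$ the element $g_n$ maps a given compact subset of
$Z\setminus B(p,s)$ into a given neighbourhood of $B(q,\pi-s)$.

Suppose the claim fails. Then $B(\xi,r)\cap B(\xi',\pi-r)=\emptyset$. By
compactness, $B(\xi,r+\e)\cap B(\xi',\pi-r+2\e)=\emptyset$ for some
$\e\in(0,r/2)$. Choose an open set $W\supset B(\xi,r+\e)$ whose closure misses
$B(\xi',\pi-r+2\e)$. Since $\xi$ and $\xi'$ are antipodal, there is also an open
set $W'\supset B(\xi',r-2\e)$ whose closure misses $B(\xi,\pi-r+\e)$.

By Claim~\ref{generic}(i) there are pairwise antipodal points
$p_0,\dots,p_4\in M$. Choose $\eta_0\in B(p_0,r)$. By the triangle inequality,
for $1\leq i\leq4$ there are open sets
$$
U_i\supset B(p_i,r-\e),\qquad V_i\supset B(p_i,\pi-r-\e)
$$
such that $U_i\cap V_j=\emptyset$ for $i\neq j$ and
$\eta_0\notin\overline{U_i}\cup V_i$.

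Take $g_1,g_2,g_3\in H$ far along sequences $p_1\leadsto\xi$,
$\xi'\leadsto\xi'$ and $\xi\leadsto p_2$, respectively. Then
\begin{alignat*}{3}
g_1(Z\setminus V_1)&\subset W,&\qquad g_2W&\subset W',&\qquad g_3W'&\subset U_2,\\
g_3^{-1}(Z\setminus V_2)&\subset W,&\qquad g_2^{-1}W&\subset W',&\qquad g_1^{-1}W'&\subset U_1.
\end{alignat*}
So $g=g_3g_2g_1$ satisfies $g(Z\setminus V_1)\subset U_2$ and
$g^{-1}(Z\setminus V_2)\subset U_1$. In the same way we find $h\in H$ with
$h(Z\setminus V_3)\subset U_4$ and $h^{-1}(Z\setminus V_4)\subset U_3$.
Every non-empty reduced word in $g,h$ now moves $\eta_0$ into some $U_i$.
Hence $\langle g,h\rangle$ is free and discrete, a contradiction.
\end{proof}

Taking $Z=M$, and interchanging $\xi$ and $\xi'$ when $r>\pi/2$, we obtain:
\begin{itemize}
\item[(L)] {\it If $\xi,\xi'\in M$ are antipodal and $0<r<\pi$, then $M$ contains
the point at distance $r$ from $\xi$ on some geodesic of length $\pi$ from $\xi$
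to $\xi'$.}
\end{itemize}

Suppose first that $X$ is a symmetric space or a Euclidean building. Each point
of $\partial X$ has a type in the model Weyl chamber. The type depends
continuously on the point and is $G$-invariant up to a finite symmetry group,
and angles between points of given types take finitely many values
\cite[Section~4]{KL}. By Claim~\ref{generic}(ii), only finitely many types occur
in $M$. This contradicts (L).

\bigskip

Now suppose that $X$ has no 3-flats. From here on, ``flat'' means 2-flat.
By \cite[Theorems~A and~C]{Kle}, compact subsets of the Tits boundary have
dimension at most 1, and asymptotic cones of $X$ have geometric dimension at
most 2. We record three consequences.

First, there is no embedded circle of length less than $2\pi$ in the Tits
boundary. Such a circle would be null-homotopic in a compact set of dimension~1,
of which it would be a retract. Therefore:
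\begin{itemize}
\item[(G)] {\it An injective path of length at most $\pi$ in the Tits boundary is
a geodesic.}
\end{itemize}
It follows that two distinct geodesics of length $\pi$ with the same endpoints
form an isometrically embedded circle. It also follows that if
$\angle(\zeta,\cdot)<\pi$ along a geodesic $\sigma$, then
$\angle(\zeta,\sigma(s))=d_0+|s-s_0|$ for some $d_0,s_0$. In particular, on such a
geodesic of length $2t$, the value at the midpoint is $t$ less than the larger of
the values at the ends.

Secondly, every isometrically embedded circle of length $2\pi$ is the boundary
of a flat. Indeed, by \cite[Proposition~2.1]{Lee} it bounds either a flat or a
hemisphere.

Thirdly, the union of the lines parallel to a given line splits as $\R\times Y$,
and the {\it cross-sections} $Y$ are uniformly hyperbolic. Otherwise a rescaled
ultralimit $Y'$ of cross-sections would not be a tree, and an asymptotic cone of
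$X$ would contain $\R\times Y'$, of dimension at least~3. Fix $\delta>0$ such that,
in every cross-section, triangles (possibly with ideal vertices) are
$\delta$-slim, parallel lines are within $\delta$ of each other, and asymptotic
rays eventually come within $\delta$ of each other.

\begin{claim}\label{nofix}
The group $H$ fixes no point of $\partial X$.
\end{claim}

\begin{proof}
Suppose that $H$ fixes $\zeta$. We use the transverse space $Y=X_\zeta$ of
\cite[Section~2.1.3]{Lee}. It is the metric completion of the set of rays to
$\zeta$, where the distance between two rays is the infimum of the distances
between their points. It is CAT(0), and the natural map $X\to Y$ is 1-Lipschitz
and $H$-equivariant. Translating points far along a ray to $\zeta$ into a compact
set and passing to a limit embeds $Y$ in a cross-section. So $Y$ is proper and
hyperbolic.

A Schottky group for the action of $H$ on $Y$ would be discrete in $G$. By the
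classification of actions on hyperbolic spaces, either $H$ fixes a point of $Y$,
or a subgroup of index at most 2 fixes some $\zeta'\in\partial Y$. In the second
case this subgroup fixes a point of $Y_{\zeta'}$, which is bounded. Replace $H$ by
this subgroup. Let $N$ be the intersection of the kernels of the Busemann
characters at $\zeta$ and, in the second case, at $\zeta'$.

An isometry that preserves $f_\zeta$ moves points far along a ray to $\zeta$ by
almost the amount by which it moves that ray in $X_\zeta$. The same holds for
$\zeta'$. Hence each finite subset of $N$ moves some point of $X$ arbitrarily
little, and so every finitely generated subgroup of $N$ has drift zero.
By Claim~\ref{drift}, $N$ has amenable closure. As $H/N$ is abelian, so does $H$,
a contradiction.
\end{proof}

\begin{claim}\label{antipodal}
For each $\zeta\in\partial X$, the set of points antipodal to $\zeta$ has full
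$\nu$-measure.
\end{claim}

\begin{proof}
Consider the nested compact $H$-invariant sets
$$
Z_t=\{\zeta\in\partial X\mid\angle(\zeta,\alpha)\leq\pi-t\text{ for all }\alpha\in M\}.
$$
Suppose the claim fails. Then $K=\{\alpha\mid\angle(\zeta,\alpha)\leq\pi-t\}$ has
positive measure for some $\zeta$ and some $t>0$. Choose $h_n\in H$ with
$\nu(h_nK)\to1$. Each point of $M$ is a limit of points of $h_nK$, so every
accumulation point of $h_n\zeta$ lies in $Z_t$. Let $\lambda>0$ be the largest
number with $Z_\lambda\neq\emptyset$. Since $M$ contains antipodal points,
$\lambda\leq\pi/2$.

If $Z\subset Z_\lambda$ is non-empty, closed and $H$-invariant, then each
$\alpha\in M$ is within angle $\lambda$ of $Z$. Indeed, for $\zeta\in Z$ the
maximality of $\lambda$ gives $p_k\in M$ with $\angle(\zeta,p_k)\to\pi-\lambda$.
Apply (\ref{pi}) to sequences $p_k\leadsto\alpha$ and let $k\to\infty$.

Fix antipodal points $\alpha,\beta\in M$ and choose $\zeta_0\in Z_\lambda$ within
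$\lambda$ of $\beta$. As $\angle(\zeta_0,\alpha)\leq\pi-\lambda$, we have
$\zeta_0=\sigma(\pi-\lambda)$ for a geodesic $\sigma\colon[0,\pi]\to\partial X$
from $\alpha$ to $\beta$. Let $\sigma'$ be any other such geodesic and let
$0<s<2\lambda$. Measuring in the circle $\sigma\cup\sigma'$, we find
$$
\angle(\sigma'(s),\zeta_0)=\pi-|\lambda-s|>\pi-\lambda,
$$
so $\sigma'(s)\notin M$. By (L), $\sigma([0,2\lambda])\subset M$.

Each $\zeta\in Z_\lambda$ is therefore within $\pi-\lambda$ of every point of this
arc, and so within $\pi-2\lambda$ of its midpoint $\sigma(\lambda)$. If
$\lambda=\pi/2$, then $Z_\lambda$ is a single point, contrary to Claim~\ref{nofix}.
Thus $\lambda<\pi/2$. Since each point of $M$ is within $\lambda$ of $Z_\lambda$,
we also get $\sigma(\lambda)\in Z_\lambda$.

Hence $Z=Z_\lambda\cap M$ is non-empty. Choose $r$ with
$\lambda<r<\min\{2\lambda,\pi/2\}$. By Claim~\ref{pingpong}, $Z$ contains the point
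at distance $r$ from $\alpha$ on some geodesic to $\beta$. This point lies in $M$,
so it is $\sigma(r)$. Now $\sigma(\lambda)$ and $\sigma(r)$ both lie in
$Z_\lambda$. Every point between them is at angle less than $\pi$ from every point
of $M$, so their midpoint lies in $Z_{\lambda+(r-\lambda)/2}$. This contradicts the
choice of $\lambda$.
\end{proof}

By Claim~\ref{nofix}, $G$ has no fixed point at infinity. As $X$ is irreducible
and not a symmetric space, \cite[Theorem~1.1]{CM} shows that $G$ is totally
disconnected and that each of its elements is elliptic or hyperbolic. By
\cite[Theorem~6.1]{CM}, pointwise stabilizers of balls are then open. That is:
\begin{itemize}
\item[(S)] {\it If $g_n\to g$ in $G$, then $g_n=g$ on any given ball for all large $n$.}
\end{itemize}
It follows that for each $L\geq0$ there is $c_L>0$ such that
\begin{equation}\label{gap}
d(x,gx)\geq L+c_L\,d(x,\Min(g))\quad\text{if }|g|=L\text{ and }d(x,\Min(g))\geq1.
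\end{equation}
By convexity it suffices to check this when $d(x,\Min(g))=1$. If it failed, then
after conjugating we would have $g_n\to g$ and $x_n\to x$ with $|g_n|=L$,
$d(x_n,\Min(g_n))=1$ and $d(x,gx)=L$. But then (S) gives $x\in\Min(g_n)$ for
large $n$, which is absurd.

\begin{claim}\label{hyperbolic}
The group $H$ contains a hyperbolic element $a$, and $a^\pm\in M$.
\end{claim}

\begin{proof}
Take antipodal $\alpha,\beta\in M$ and $g_n\colon\alpha\leadsto\beta$ in $H$.
By (\ref{pi}) and induction, $g_n^i\beta\to\beta$ for each $i\geq0$.
If $\eta_n\to\beta$, then (\ref{slope}) and convexity on $[o,g_n^{-1}o]$ show that
$f_{\eta_n}(g_n^{-1}o)-f_{\eta_n}(o)$ is asymptotic to $d(o,g_no)$. Now
$$
d(o,g_n^jo)\geq f_\beta(g_n^{-j}o)-f_\beta(o)
=\sum_{i=0}^{j-1}\bigl(f_{g_n^i\beta}(g_n^{-1}o)-f_{g_n^i\beta}(o)\bigr),
$$
so $d(o,g_n^jo)/d(o,g_no)\to j$ for each $j$. If $g_n$ is elliptic, then
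(\ref{gap}) gives $d(o,g_n^jo)\leq2\max\{1,d(o,g_no)/c_0\}$. Taking $j>2/c_0$, we
see that $a=g_n$ is hyperbolic for large $n$.

By Claim~\ref{antipodal}, some $\eta\in M$ is antipodal to both $a^+$ and $a^-$.
By (\ref{pi}), $a^{\pm k}\eta\to a^\pm$ as $k\to\infty$.
\end{proof}

Put $L=|a|$. For any $g\in G$ with $|g|=L$, let $P_g=\R\times Y_g$ be the union of
the lines parallel to its axes. Then $g(t,y)=(t+L,\bar gy)$ for an isometry
$\bar g$ of $Y_g$, and $\Min(g)=\R\times\Fix(\bar g)$. Each $y\in\partial Y_g$
determines a geodesic $\sigma_y\colon[0,\pi]\to\partial P_g$ from $g^+$ to $g^-$,
and $g\sigma_y=\sigma_{\bar gy}$. Every geodesic of length $\pi$ from $g^+$ to
$g^-$ has this form: the Busemann functions of its interior points are affine on
an axis, so the rays from the axis to such a point span a flat half-plane.

Set $C=2\delta+\max\{1,3\delta/c_L\}$ and $D=C+\delta+1$. Call a line $\gamma$ in
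$Y_g$ {\it central} if $d(\gamma(0),\Fix(\bar g))\leq C$. We need the following
observation.
\begin{itemize}
\item[(C)] {\it If $y,y'\in\partial Y_g$ and $\bar gy'\neq y'$, then there is a
central line from $y$ to one of $y'$ and $\bar gy'$.}
\end{itemize}
Indeed, on the ray from a point of $\Fix(\bar g)$ to $y'$ choose $p$ with
$d(p,\bar gp)=3\delta$. This point is not within $\delta$ of the translated ray,
so it is within $\delta$ of a line from $y'$ to $\bar gy'$. Hence it is within
$2\delta$ of a line from $y$ to $y'$ or to $\bar gy'$. By (\ref{gap}),
$d(p,\Fix(\bar g))\leq C-2\delta$.

The next claim says that a flat which is almost tangent to an axis must follow
it for ever.

\begin{claim}\label{follow}
There is $\e>0$ with the following property. Let $|g|=L$, let $\ell$ be an axis of
$g$, and let $F$ be a flat with $d(\ell(0),F)\leq D$. Suppose that $\partial F$
contains points $\eta,\omega$ such that $f_\eta\circ\ell$ has slope at least
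$1-\e$ on $[-1/\e,\infty)$ and $\angle(\omega,g^+)\leq\e$. Then $g^+\in\partial F$.
\end{claim}

\begin{proof}
Suppose that $g_n,\ell_n,F_n,\eta_n,\omega_n$ are counterexamples for $\e_n\to0$.
We pass to subsequences freely. After conjugating, $g_n\to g$ and $\ell_n\to\ell$,
where $\ell=\R\times\{y_0\}\subset P_g$ is an axis of $g$ and $|g|=L$. Put $Y=Y_g$.

Fix $R>0$. On the tube $\R\times B(y_0,R)$ define
$\phi_n(t,y)=g_n^kg^{-k}(t,y)$, where $k=\lfloor t/L\rfloor$. By (S), for large $n$
replacing $k$ by $k-1$ or $k+1$ does not change this value. So $\phi_n$ is a local
isometry, and hence an isometric embedding \cite[II.4.14]{BH}. It satisfies
$\phi_ng=g_n\phi_n$, and it is the identity for $0\leq t\leq L$. The formula does
not depend on $R$, so $\phi_n$ is an isometric embedding on any given tube once
$n$ is large.

The convex function $d(\ell_n(t),F_n)$ is unbounded on $[0,\infty)$. Choose
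$t_n>0$ at which it equals $D+\delta+1$, and put $k_n=\lfloor t_n/L\rfloor$.
We may assume that
$$
F_n\to F,\qquad g_n^{-k_n}F_n\to F',\qquad t_n-k_nL\to\tau,\qquad
\bar g^{\,k_n}\to\psi\in\Isom(Y).
$$
The slope hypothesis and (\ref{slope}) show that $\eta_n$ and $g_n^{-k_n}\eta_n$
converge to $g^-$. Likewise $\omega_n$ and $g_n^{-k_n}\omega_n$ converge to $g^+$.
Hence $F=\R\times\gamma_0$ and $F'=\R\times\gamma'$ for lines $\gamma_0,\gamma'$ in
$Y$. Parametrize these lines from their nearest points to $y_0$, and put
$\gamma_1=\psi\gamma'$. Then
\begin{equation}\label{far}
d(y_0,\gamma_0)\leq D,\qquad d(y_0,\gamma_1)=D+\delta+1.
\end{equation}
Also $t_n\to\infty$, because $F$ is at constant distance from $\ell$.

Let $q_n$ and $q_n'$ be the points of $F_n$ nearest to $\ell_n(0)$ and
$\ell_n(t_n)$. Let $e_n$ be a unit vector in $F_n$ perpendicular to $[q_n,q_n']$.
This segment stays at bounded distance from $\ell_n$. So it converges to a ray to
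$g^+$, and its translate by $g_n^{-k_n}$ converges to a ray to $g^-$. After
orienting the lines suitably we have, for each $s\in\R$,
$$
q_n+se_n\to(0,\gamma_0(s)),\qquad g_n^{-k_n}(q_n'+se_n)\to(\tau,\gamma'(s)).
$$
Thus the distances from $q_n+se_n$ to $\phi_n(0,\gamma_0(s))$, and from
$q_n'+se_n$ to $\phi_n(t_n,\gamma_1(s))$, tend to $0$. Let $\theta(s)$ be the
midpoint of $[\gamma_0(s),\gamma_1(s)]$. By convexity, the distance from the
midpoint of $[q_n+se_n,q_n'+se_n]$ to $\phi_n(t_n/2,\theta(s))$ tends to $0$.
As $F_n$ is flat, it follows that $d(\theta(s),\theta(s'))=|s-s'|$.

If $\gamma_0(+\infty)\neq\gamma_1(+\infty)$, then hyperbolicity of $Y$ would keep
$\theta(s)$ bounded as $s\to+\infty$. The same applies at $-\infty$. Hence
$\gamma_0$ and $\gamma_1$ are parallel, and so within $\delta$ of each other.
This contradicts (\ref{far}).
\end{proof}

Fix $r_0>0$ with $r_0<\min\{\e,\pi/4\}$ and $\cos r_0>1-\e$.

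\begin{claim}\label{two}
Let $|g|=L$, let $\gamma$ be a central line in $Y_g$ from $y$ to $y'$, and let
$0<r<r_0$. Then the only geodesics from $\upsilon=\sigma_y(\pi-r)$ to
$\omega=\sigma_{y'}(r)$ are the two half-circles in the boundary of
$E=\R\times\gamma$.
\end{claim}

\begin{proof}
One of the half-circles has $g^-$ in its interior, and the other has $g^+$ in its
interior. A third geodesic, together with the first half-circle, would bound a
flat $F$ with $g^+\notin\partial F$. The distance to $F$ is bounded on a
half-plane of $E$ that contains balls about $(-kL,\gamma(0))$ of radii tending to
infinity. Along a subsequence, therefore, $g^kE$ and $g^kF$ converge as
$k\to\infty$ to parallel flats $\R\times\gamma'$ and $\R\times\gamma''$. These are
within $\delta$ of each other.

Let $\ell$ be an axis of $g$ with $d(\ell(0),(0,\gamma(0)))\leq C$. We conclude
that $d(\ell(-kL),F)\leq D$ for some $k$. The function $f_\upsilon\circ\ell$ has
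constant slope $\cos r$. After shifting the parameter of $\ell$,
Claim~\ref{follow} gives $g^+\in\partial F$, a contradiction.
\end{proof}

We return to the element $a$. Unless otherwise stated, $\sigma_y$ now refers to $P_a$.

\begin{claim}\label{moved}
If $0<r<r_0$ and $\sigma_y(r)\in M$, then $\bar ay\neq y$.
\end{claim}

\begin{proof}
Put $\omega=\sigma_y(r)$. Applying Claim~\ref{antipodal} to a countable dense subset
of $\sigma_y$, we find $\eta\in M$ antipodal to every point of $\sigma_y$. By (L)
there is a geodesic of length $\pi$ from $\omega$ to $\eta$. Let $m$ be its
midpoint. This geodesic meets $\sigma_y$ only at $\omega$, so by (G)
$$
\angle(m,\sigma_y(s))=\pi/2+|s-r|\qquad(0\leq s\leq\pi/2).
$$

Suppose that $\bar ay=y$. Then $\Fix(\bar a)$ contains a ray $\rho$ to $y$. By
(\ref{slope}), for each fixed $s\in(0,\pi/2)$,
$$
\lim_{n\to\infty}\frac{f_m(n\cot s,\rho(n))}{n}=\frac{\sin|s-r|}{\sin s}.
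$$
Hence, for large $n$, the convex function $f_m$ attains its minimum on the axis
$\R\times\{\rho(n)\}$ at a point $x_n=(t_n,\rho(n))$. Moreover $t_n/n\to\cot r$ and
$f_m(x_n)/n\to0$.

Choose $h_n\in G$ with $h_nx_n$ bounded. Along a subsequence, $h_nx_n\to x$,
$h_nah_n^{-1}\to g$ and $h_nm\to m'$. The half-planes $h_n(\R\times\rho)$ converge
to a flat $E=\R\times\gamma$ consisting of axes of $g$, and $|g|=L$. The points
$h_n\omega$ converge to $\omega'=\sigma_{\gamma(+\infty)}(r)\in\partial P_g$. The
segments $h_n[x_n,(0,\rho(0))]$ converge to the ray from $x$ to
$\upsilon'=\sigma_{\gamma(-\infty)}(\pi-r)$.

By lower semicontinuity, $\angle(m',\omega')\leq\pi/2$. The average slope of $f_m$
on $[x_n,(0,\rho(0))]$ tends to $0$. By convexity, $f_{m'}\leq f_{m'}(x)$ on the
limiting ray, and so $\angle(m',\upsilon')\leq\pi/2$. Thus $m'$ is the midpoint of
a geodesic from $\upsilon'$ to $\omega'$. By Claim~\ref{two}, $m'$ is one of the two
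directions in $E$ perpendicular to $\omega'$. Then $f_{m'}$ has constant slope
$\pm\sin r\neq0$ on the axis of $g$ through $x$. This is impossible, since its
minimum on that axis is attained at $x$.
\end{proof}

We next find an arc in $M$. By (L) applied to $a^\pm$, for each $s\in(0,\pi)$ there
is $y$ with $\sigma_y(s)\in M$, and then also $\sigma_{\bar ay}(s)\in M$. Take
$r<r_0/2$ and points $\sigma_y(\pi-r)$ and $\sigma_{y'}(r)$ of $M$. By
Claim~\ref{moved}, $\bar ay'\neq y'$. By (C), we may assume that a central line
joins $y$ to $y'$. Now Claim~\ref{two} and (L) show that, for each $s\in(0,r)$,
at least one of $\sigma_{y'}(r-s)$ and $\sigma_{y'}(r+s)$ lies in $M$. Since $M$ is
closed, there is an interval $J=[r_1-\kappa,r_1+\kappa]\subset(0,r_0)$, with
$\kappa>0$, such that $\sigma_{y'}(J)\subset M$.

Choose $y$ afresh so that $\upsilon=\sigma_y(\pi-r_1)\in M$. Replacing $y'$ by
$\bar ay'$ if necessary, we may again assume that a central line $\gamma$ joins $y$
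to $y'$. Put $E=\R\times\gamma$, $x=(0,\gamma(0))$ and $\omega_s=\sigma_{y'}(s)$.
Let $m_\pm$ be the midpoint of the half-circle of $\partial E$ that runs from
$\upsilon$ to $\omega_{r_1}$ through $a^\pm$. For $\eta\in\partial X$ and $s\in J$
define
$$
N(\eta,s)=\{m\in\partial X\mid\angle(m,\eta)\leq\pi/2,\ \angle(m,\omega_s)\leq\pi/2\}.
$$

By Claim~\ref{two}, $N(\upsilon,r_1)=\{m_+,m_-\}$. If $s>r_1$, then the unique
geodesic from $\upsilon$ to $\omega_s$ has length $\pi-(s-r_1)$ and passes through
$m_-$. For $m\in N(\upsilon,s)$, the path $[\upsilon,m]\cup[m,\omega_s]$ contains
this geodesic by (G). Hence either $m=m_-$ or $m_-\in[m,\omega_s]$, and in both
cases $\angle(m,m_-)\leq\kappa$. Similarly, if $s<r_1$, then $N(\upsilon,s)$ lies
within angle $\kappa$ of $m_+$. The closed balls of angular radius $\kappa$ about
$m_+$ and $m_-$ are compact and disjoint. Choose disjoint closed neighbourhoods
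$K_+$ and $K_-$ of them.

By Claim~\ref{antipodal}, there are points $\eta_n\in M$ converging to $\upsilon$,
each antipodal to $a^+$ and to every $\omega_s$ with $s\in J$. By (L), the sets
$N(\eta_n,s)$ are non-empty. By compactness and lower semicontinuity, for large $n$
they all lie in $K_+\cup K_-$, and
$$
N(\eta_n,r_1-\kappa)\subset K_+,\qquad N(\eta_n,r_1+\kappa)\subset K_-.
$$
The two sets $\{s\in J\mid N(\eta_n,s)\cap K_\pm\neq\emptyset\}$ are closed and
non-empty, and they cover $J$. So they have a common point $s_n$. Choose
$m_n^\pm\in N(\eta_n,s_n)\cap K_\pm$. If $s$ is an accumulation point of $s_n$, then
$N(\upsilon,s)$ meets both $K_+$ and $K_-$. Hence $s_n\to r_1$ and
$m_n^\pm\to m_\pm$.

The points $m_n^\pm$ are the midpoints of two distinct geodesics from $\eta_n$ to
$\omega_{s_n}$. These geodesics bound a flat $F_n$. The four quarter-circles of
$\partial F_n$ have endpoints converging to $\upsilon,m_+,\omega_{r_1},m_-$.
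By lower semicontinuity and uniqueness of short geodesics, every
$\zeta\in\partial E$ is a limit of points of $\partial F_n$.

We show that $d(x,F_n)\leq\delta+1$ for large $n$. Otherwise, let $p$ be an
accumulation point of the points at distance $\delta+1$ from $x$ on the shortest
segments from $x$ to $F_n$. Busemann functions of points of $\partial F_n$ do not
increase along such a segment. So $f_\zeta(p)\leq f_\zeta(x)$ for all
$\zeta\in\partial E$. Taking $\zeta=a^\pm$ gives $p=(0,p')\in P_a$. Taking
$\zeta=\gamma(\pm\infty)$ shows that $p'$ lies on a line parallel to $\gamma$, at
the same level as $\gamma(0)$. Then $d(p,x)\leq\delta$, a contradiction.

Finally, let $\ell$ be an axis of $a$ with $d(\ell(0),x)\leq C$, so that
$d(\ell(0),F_n)\leq D$ for large $n$. The slope of $f_\upsilon\circ\ell$ is
$\cos r_1>1-\e$. Hence, for large $n$, the function $f_{\eta_n}\circ\ell$ increases
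by more than $1-\e$ on $[-1/\e-1,-1/\e]$. By convexity it has slope at least $1-\e$
on $[-1/\e,\infty)$. Also $\angle(\omega_{s_n},a^+)=s_n<\e$. Claim~\ref{follow}
therefore gives $a^+\in\partial F_n$. But $a^+$ is antipodal to $\eta_n$, whose only
antipode on the circle $\partial F_n$ is $\omega_{s_n}\neq a^+$. This contradiction
completes the proof of Theorem~\ref{thm}.

\section{Application}

We consider discrete groups acting on products. Let $X_1,\dots,X_k$ be proper,
geodesically complete CAT(0) spaces with cocompact isometry groups. Suppose that
each $X_i$ is a symmetric space, a Euclidean building, or a space without 3-flats.
The last condition holds whenever $\dim X_i\leq2$. For example, it holds for the
universal cover of a finite, piecewise Euclidean or piecewise hyperbolic,
non-positively curved 2-complex without free faces. It also holds for the
development of a non-spherical Pride group with three non-trivial vertex groups
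and finite edge groups (see \cite[II.5.10 and Chapter~II.12]{BH}).

The product $X=X_1\times\dots\times X_k$ satisfies the hypotheses of
Theorem~\ref{thm}. A group acting properly on $X$ has finite kernel and discrete,
hence closed, image in $\Isom(X)$. If the action is also cocompact, then amenable
subgroups are virtually abelian \cite[Corollary~B]{AB}. We obtain the following,
in which the action need not be virtually a product of actions on the factors.

\bigskip\noindent
{\bf Corollary.}
{\it Let $\Gamma$ act properly by isometries on $X_1\times\dots\times X_k$.
Then every subgroup of $\Gamma$ is amenable or contains a non-abelian free
subgroup. If the action is cocompact, then every subgroup of $\Gamma$ is virtually
abelian or contains a non-abelian free subgroup.}

\end{document}
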